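\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{mathtools,amssymb,amsthm}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[Large deviations of $S(t)$: a short proof]{A short proof of Dobner's large deviation bound for the argument of the zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dobner proved a lower bound of Gaussian type for the measure of the set of $t\in[T,2T]$ with $\pm S(t)\ge V$, valid for $\sqrt{\log\log T}\le V\ll(\log T/\log\log T)^{1/3}$. We give a short proof of the full result. Zeros off the critical line are handled by the positivity of a kernel, with no need for high moments of $S(t+h)-S(t)$. Primes are handled by a product of linear factors, which requires neither truncation nor optimization. One more mean value estimate raises the exponent from $1/3$ to $1/2$ without using the Riemann hypothesis.
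\end{abstract}
\maketitle

\section{Introduction}
Write
\[
S(t)\coloneqq\frac1\pi\Im\log\zeta\left(\tfrac12+it\right),
\]
where the plane is cut horizontally leftwards from every zero and from the pole, and the logarithm is real at $s=2$. The values of $S$ at its jumps will play no role. By the Riemann--von Mangoldt formula, the number of zeros $\rho=\beta+i\gamma$ with $0<\gamma\le t$ is $\frac t{2\pi}\log\frac t{2\pi e}+\frac78+S(t)+O(1/t)$, so $S(t)$ records the surplus or deficit of zeros below height $t$.

\subsection{Main result}
Selberg \cite{selberg} showed that on $[T,2T]$ the function $S(t)$ is approximately Gaussian, with variance of order $\log\log T$. Our purpose is to give a simple proof of the following estimate for the tails, which is the main theorem of Dobner \cite{dobner}.

\begin{theorem}\label{thm1}
There are absolute constants $\kappa,D>0$ with the following property. If $T$ is large and $\sqrt{\log\log T}\le V\le\kappa\big(\frac{\log T}{\log\log T}\big)^{1/3}$, then for either sign
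\[
\meas\{t\in[T,2T]\colon\pm S(t)\ge V\}\ge T\exp\left(-D\frac{V^2}{\log\frac{\log T}{V^3\log V}}\right).
\]
\end{theorem}

The largest admissible $V$ recovers Tsang's theorem \cite{tsang86} that $S(t)=\Omega_\pm((\log t/\log\log t)^{1/3})$.

\subsection{Proof methods}
Like Tsang and Dobner, we begin with Selberg's formula, which writes a local average of $\log\zeta$ as a Dirichlet polynomial plus a sum over zeros to the right of the critical line. We then depart from \cite{dobner} in three places.

First, Dobner bounds the sum over zeros in absolute value. This requires counting zeros in short intervals, which he does by means of Tsang's uniform estimates for high moments of $S(t+h)-S(t)$. We choose a kernel for which the sum lies in a narrow sector about the positive real axis. The sum can then be dropped once a small multiple of $\log|\zeta|$ has been added to $S$, and the mean square of $\zeta$ shows that this addition is harmless.

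Second, we replace the truncated multiplicative resonator of \cite[Section 5]{dobner} by a product of $k$ linear factors. It is short by construction, and its moments can be read off one factor at a time.

Third, we average against the resonator before estimating any set of large values. The smoothing is then removed by fixing one shift, and a single use of H\"older's inequality ends the proof. One choice of parameters serves for all $V$.

The proof of Theorem~\ref{thm1} is complete at the end of Section~\ref{sec:thm1}. Sharpening one of its inequalities gives the following stronger result, which Dobner \cite[Thm.~2]{dobner} deduced from the Riemann hypothesis.

\begin{theorem}\label{thm2}
There are absolute constants $\widetilde\kappa,\widetilde D>0$ with the following property. If $T$ is large and $\sqrt{\log\log T}\le V\le\widetilde\kappa\big(\frac{\log T}{\log\log T}\big)^{1/2}$, then for either sign
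\[
\meas\{t\in[T,2T]\colon\pm S(t)\ge V\}\ge T\exp\left(-\widetilde D\frac{V^2}{\log\frac{\log T}{V^2\log V}}\right).
\]
\end{theorem}

This contains Montgomery's conditional result \cite{montgomery} that $S(t)=\Omega_\pm((\log t/\log\log t)^{1/2})$. We know of no earlier proof of either statement that avoids the Riemann hypothesis.

\subsection{Related work}
Tsang \cite{tsang93} used a kernel with positive real part to discard zeros when seeking large values of $\log|\zeta|$. Dobner recalls this in the remark closing \cite[Section 2]{dobner}, and notes that the imaginary part has no such sign. Our Lemma~\ref{lem:zeros} extends Tsang's idea to directions close to the imaginary one. Controlling zeros through the concavity of the logarithm and a mean square goes back to Littlewood (see \cite[Ch.~9]{titchmarsh}).

We use the resonance method in the form due to Soundararajan \cite{sound}, who also derived measure bounds from it. When each of our factors involves just one prime, the resonator is essentially the finite Euler product used by Aistleitner \cite{aistleitner}. Splitting a sum into blocks in order to bound its tail from below is a familiar device in probability; see Montgomery-Smith \cite{ms}. The use of Selberg's mean square bound for $S(t)$ in the last step is taken from \cite{dobner}.

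Zhao \cite{zhao} has proved related measure bounds for $S(t+h)-S(t)$ by Tsang's method of high moments. Hughes \cite{hughes} finds the exact order of the tails of $S(t)$ for $V\ll\log\log T$. His input is a recent theorem of Alp\"oge, quoted in \cite{hughes} as placing all nontrivial zeros on the critical line. We have not examined that theorem, and nothing here depends on it. Granting it, both theorems above also follow from Dobner's conditional argument. In that case one may skip our Section~\ref{sec:zeros} and set $\eps=0$ below, and the second and third simplifications still apply.

\section{Further details on proof methods}\label{sec:details}
We first describe the sizes involved; this paragraph is motivation only. Near the top of the range we smooth at scale $1/\lambda$ with $\lambda\approx\log V$, and we use a resonator with $k\approx V^2$ factors. It singles out a proportion $e^{-O(k)}$ of the interval, so a zero density estimate lets us ignore zeros with $\beta-\frac12$ much larger than $k/\log T$. The other zeros contribute a complex number with argument at most $\eps\approx\lambda k/\log T$ in size. The price of dropping them is $\eps M$, where $M$ is the resonated mean of $\log(1+|\zeta|)$, and we need this to be small compared with $V$. The easy bound $M\ll V^2$ allows $V^3\log V\ll\log T$. The sharper bound $M\ll V$ allows $V^2\log V\ll\log T$.

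Apart from the estimates of Chebyshev and Mertens, the proof of Theorem~\ref{thm1} quotes the following classical facts. If $t\in[T,2T]$ is not the ordinate of a zero, then
\begin{equation}\label{eq:crude}
S(t)\ll\log T,\qquad\int_{1/2}^2|\log\zeta(\sigma+it)|\,d\sigma\ll\log T.
\end{equation}
Both follow from the formula $\log\zeta(s)=\sum_{|\gamma-t|\le1}\log(s-\rho)+O(\log t)$, in which the sum has $O(\log t)$ terms \cite[Thms.~9.2, 9.6(B)]{titchmarsh}. Uniformly for $\frac12\le\sigma\le1$, the number of zeros with $\beta>\sigma$ and $0<\gamma\le T$ satisfies \cite[Thm.~9.19(A)]{titchmarsh}
\begin{equation}\label{eq:density}
N(\sigma,T)\ll T^{3/2-\sigma}\log^5T.
\end{equation}
Finally, by \cite[Thm.~7.3]{titchmarsh} and \cite[Thm.~6]{selberg},
\begin{equation}\label{eq:squares}
\int_T^{2T}|\zeta(\tfrac12+it)|^2\,dt\ll T\log T,\qquad\int_T^{2T}S(t)^2\,dt\ll T\log\log T.
\end{equation}

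Throughout, $T$ is large, all implied constants are absolute, and
\begin{equation}\label{eq:standing}
\log\log T\le\lambda\le\tfrac1{16}\log T,\qquad H\coloneqq e^{2\lambda},\qquad I\coloneqq[\tfrac54T,\tfrac74T].
\end{equation}
Thus $\log T\le e^\lambda$, and $t+u\in[T,2T]$ whenever $t\in I$ and $|u|\le H$. We write $\av{F}$ for the average of $F(t)$ over $t\in I$.

\section{Convolution formula}
Our kernel is $K_\lambda(z)\coloneqq\lambda\omega(\lambda z)$, where
\[
\omega(z)\coloneqq\frac1{2\pi}\int_{-1}^1(1-|\xi|)^2e^{i\xi z}\,d\xi=\frac{2(z-\sin z)}{\pi z^3}.
\]
Unlike the Fej\'er kernel used in \cite{dobner}, this entire function has no real zeros. Indeed, for real $x,y$ the closed form gives
\begin{equation}\label{eq:omega}
\omega(x)\asymp\frac1{1+x^2},\qquad\omega(x+iy)\ll\frac{e^{|y|}}{1+x^2}.
\end{equation}
By Fourier inversion, $\int_\R K_\lambda(u)n^{-iu}\,du=\max(0,1-\frac{\log n}\lambda)^2$ for $n\ge1$. In particular, $K_\lambda$ is a probability density on $\R$.

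The next lemma is a truncated form of Selberg's formula (compare \cite[Lemma 5]{tsang86}). We include the standard proof.

\begin{lemma}\label{lem:conv}
For almost all $t\in I$,
\[
\int_{-H}^H\log\zeta(\tfrac12+i(t+u))K_\lambda(u)\,du=D_\lambda(t)+Z_\lambda(t)+O(1),
\]
where, with zeros counted according to multiplicity,
\begin{align*}
D_\lambda(t)&\coloneqq\sum_{2\le n\le e^\lambda}\Big(1-\frac{\log n}\lambda\Big)^2\frac{\Lambda(n)}{\log n}\,n^{-1/2-it},\\
Z_\lambda(t)&\coloneqq2\pi\sum_{\substack{\beta>1/2\\|\gamma-t|<H}}\int_0^{\beta-1/2}K_\lambda(\gamma-t-i\alpha)\,d\alpha.
\end{align*}
\end{lemma}

\begin{proof}
Suppose that neither of $t\pm H$ is an ordinate, and write $s=\frac12+\alpha+i(t+u)$. Apply Cauchy's theorem to $\log\zeta(s)K_\lambda(u-i\alpha)$ in the rectangle $0\le\alpha\le\frac32$, $|u|\le H$, slit along the branch cuts. The left side gives the integral in the lemma. Each zero makes $\log\zeta$ larger by $2\pi i$ on the upper edge of its cut than on the lower edge, so the slits give $Z_\lambda(t)$.

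By \eqref{eq:omega} we have $K_\lambda(u-i\alpha)\ll e^{3\lambda/2}u^{-2}$. Together with \eqref{eq:crude}, this shows that the horizontal sides contribute $\ll e^{3\lambda/2}H^{-2}\log T\ll1$. On the right side $\log\zeta$ is bounded, so that integral may be extended to all $u\in\R$ with error $\ll e^{3\lambda/2}H^{-1}\ll1$. Expand $\log\zeta$ there in its Dirichlet series, and in each term move the line back to $\alpha=0$. The result is
\[
\sum_{n\ge2}\frac{\Lambda(n)}{\log n}\,n^{-1/2-it}\int_\R K_\lambda(u)n^{-iu}\,du=D_\lambda(t).\qedhere
\]
\end{proof}

\section{Contribution of the zeros}\label{sec:zeros}
We need only the direction of $Z_\lambda(t)$, and never estimate its size.

\begin{lemma}\label{lem:zeros}
There is an absolute constant $c>0$ such that, for any $0<\eps\le1$,
\[
|\Im Z_\lambda(t)|\le\eps\Re Z_\lambda(t)
\]
for all $t\in I$ outside a set $E$ of measure $\ll T\exp(7\lambda-c\eps\lambda^{-1}\log T)$.
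\end{lemma}

\begin{proof}
By \eqref{eq:omega} and Cauchy's estimate, there is a constant $C\ge1$ with $|\omega'(x+iy)|\le C\omega(x)$ for $|y|\le1$. Put $c=1/(2C)$. For $|y|\le c\eps$ we get $|\omega(x+iy)-\omega(x)|\le\frac\eps2\omega(x)$, and therefore
\[
|\Im\omega(x+iy)|\le\tfrac\eps2\omega(x)\le\eps\Re\omega(x+iy).
\]
The sector $|\Im z|\le\eps\Re z$ is a closed convex cone. It therefore contains $Z_\lambda(t)$, unless some zero has $|\gamma-t|<H$ and $\beta>\frac12+c\eps/\lambda$. By \eqref{eq:density}, the set of such $t$ has measure $\ll HT^{1-c\eps/\lambda}\log^5T$, and $H\log^5T\le e^{7\lambda}$.
\end{proof}

\section{Contribution of the Dirichlet polynomial}\label{sec:primes}
We now construct a weight under which the mean of $D_\lambda$ is large and almost purely imaginary.

\begin{lemma}\label{lem:weight}
Let $k\ge2$ be an integer such that $16k\lambda\le\log T$ and $\lambda/\log k$ exceeds a suitable absolute constant. For either sign there are a function $w\ge0$ on $I$ and a number $B\ge\frac1{12}\big(k\log\frac\lambda{\log k}\big)^{1/2}$ such that
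\[
\av w=1,\qquad\av{w^4}^{1/4}\ll2^k,\qquad\av{wD_\lambda}=\pm iB+O(1).
\]
\end{lemma}

\begin{proof}
Let $p_n$ be the $n$th prime. Deal the primes up to $e^{\lambda/2}$ into $k$ classes by setting
\[
\mathcal P_j\coloneqq\{p_n\le e^{\lambda/2}\colon n\equiv j\bmod k\},\qquad s_j\coloneqq\Big(\sum_{p\in\mathcal P_j}\frac1p\Big)^{1/2}\qquad(1\le j\le k).
\]
Since $k/p_n\ge1/p_n+\dots+1/p_{n+k-1}$ and $\log p_k\ll\log k$, Mertens' theorem gives
\begin{equation}\label{eq:sj}
ks_j^2\ge\sum_{p_k\le p\le e^{\lambda/2}}\frac1p\ge\log\frac\lambda{\log k}-O(1)\ge\frac12\log\frac\lambda{\log k}.
\end{equation}
Define
\[
A_j(t)\coloneqq\frac1{s_j}\sum_{p\in\mathcal P_j}p^{-1/2-it},\qquad R\coloneqq\prod_{j=1}^k(1\mp iA_j),\qquad w\coloneqq\frac{|R|^2}{\av{|R|^2}}.
\]

The polynomials $1\mp iA_j$ and $D_\lambda$ have length at most $e^\lambda$ and coefficients of modulus at most $1$. Let $F$ and $G$ each be a product of at most $4k$ of them. Their lengths, and the sums of the moduli of their coefficients, are then at most $T^{1/4}$. Since $\av{(m/n)^{it}}\ll T^{-3/4}$ for distinct $m,n\le T^{1/4}$, we obtain
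\begin{equation}\label{eq:model}
\av{F\overline G}=\E F\overline G+O(T^{-1/4}).
\end{equation}
Here $\E$ is the expectation when the $p^{-it}$ are replaced by independent random variables $X_p$, uniform on the unit circle; it picks out exactly the terms with $m=n$.

In this model the $A_j$ are independent and rotation invariant, with $\E|A_j|^2=1$. Also $\E|A_j|^{2m}\le m!$, because a product of $m$ primes has at most $m!$ orderings. Hence
\[
\E|R|^2=2^k,\qquad\E|R|^8\le\bigg(\sum_{m=0}^4\binom4m^2m!\bigg)^k=209^k\le2^{8k},
\]
and \eqref{eq:model} gives $\av{w^4}\ll2^{4k}$.

Next, $|1\mp iA_j|^2=1+|A_j|^2\mp iA_j\pm i\overline{A_j}$, and only the last term can correlate with a positive power of $X_p$. So for $m\ge1$ the expectation $\E X_p^m|R|^2$ equals $\pm i2^{k-1}/(s_j\sqrt p)$ if $m=1$ and $p\in\mathcal P_j$, and it vanishes if $m\ge2$ or $p$ is in no class. Thus $\E D_\lambda|R|^2=\pm i2^kB$, where
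\begin{equation}\label{eq:B}
B\coloneqq\sum_{j=1}^k\frac1{2s_j}\sum_{p\in\mathcal P_j}\frac1p\Big(1-\frac{\log p}\lambda\Big)^2\ge\frac18\sum_{j=1}^ks_j.
\end{equation}
Trivially $B\le e^\lambda\le T^{1/4}$, so \eqref{eq:model} gives $\av{wD_\lambda}=\pm iB+O(1)$. The lower bound for $B$ follows from \eqref{eq:sj} and \eqref{eq:B}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec:thm1}
Define $Y$ by $\log T=Y^3V^3\log V$, and put
\[
\lambda\coloneqq Y\log V,\qquad k\coloneqq\left\lceil\frac{10^5V^2}{\log Y}\right\rceil,\qquad\eps\coloneqq\frac1{YV}.
\]
The upper bound on $V$ gives $Y\ge1/\kappa$. Taking $\kappa$ small and $T$ large, we may therefore assume that $Y$ and $V$ exceed any given absolute constant. As $\log Y\le\log\log T\le V^2$, we have $k\asymp V^2/\log Y$, and so $k\le V^2$. Moreover
\[
\log\log T\le3\log Y+4\log V\le\lambda,\qquad k\lambda\le\frac{\log T}{Y^2},\qquad\frac\lambda{\log k}\ge\frac Y2\ge\sqrt Y.
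\]
Thus \eqref{eq:standing} holds and all three lemmas apply. Lemma~\ref{lem:weight} supplies a weight $w$ with $B\ge18V$. Since $\eps\lambda^{-1}\log T=YV^2$, the set $E$ of Lemma~\ref{lem:zeros} satisfies
\begin{equation}\label{eq:E}
e^\lambda\av{w1_E}\le e^\lambda\av{w^2}^{1/2}\av{1_E}^{1/2}\ll\exp\left(k+5\lambda-\tfrac c2YV^2\right)\le1.
\end{equation}

Now consider
\[
f(t)\coloneqq\pm\pi S(t)+\eps\log\left(1+|\zeta(\tfrac12+it)|\right),
\]
which is at least $\pm\Im\log\zeta(\frac12+it)+\eps\Re\log\zeta(\frac12+it)$. Outside $E$ we have $\pm\Im Z_\lambda+\eps\Re Z_\lambda\ge0$. Hence Lemma~\ref{lem:conv} gives, for almost all $t\in I\setminus E$,
\[
\int_{-H}^Hf(t+u)K_\lambda(u)\,du\ge\pm\Im D_\lambda(t)+\eps\Re D_\lambda(t)-O(1).
\]
For $t\in E$ this holds with $O(e^\lambda)$ in place of $O(1)$, since $f\ge-O(\log T)$ and $|D_\lambda|\le e^\lambda$. Multiply by $w(t)$ and average over $I$. By Lemma~\ref{lem:weight} and \eqref{eq:E},
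\[
\int_{-H}^H\av{w(t)f(t+u)}K_\lambda(u)\,du\ge B-O(1)>0.
\]
As $K_\lambda$ is a probability density, we can fix $u\in[-H,H]$ with $\av{w(t)f(t+u)}\ge B-O(1)$. In other words,
\begin{equation}\label{eq:shift}
\pm\pi\av{w(t)S(t+u)}\ge B-\eps M-O(1),
\end{equation}
where $M\coloneqq\av{w(t)\log(1+|\zeta(\tfrac12+i(t+u))|)}$. Jensen's inequality, Cauchy's inequality and \eqref{eq:squares} give
\begin{equation}\label{eq:M}
M\le\log\left(1+\av{w(t)|\zeta(\tfrac12+i(t+u))|}\right)\le\log\left(1+O\big(2^k\sqrt{\log T}\big)\right)\ll V^2.
\end{equation}
Thus $\eps M\ll V/Y$, and in particular $\eps M\le B/2$. Since $B\ge18V$, it follows from \eqref{eq:shift} that $\pm\av{w(t)S(t+u)}\ge2V$.

Let $U\coloneqq\{t\in I\colon\pm S(t+u)\ge V\}$. The complement of $U$ contributes at most $V$ to the last average. By H\"older's inequality, \eqref{eq:squares} and the assumption $V\ge\sqrt{\log\log T}$,
\[
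V\le\av{w^4}^{1/4}\av{S(t+u)^2}^{1/2}\av{1_U}^{1/4}\ll2^kV\av{1_U}^{1/4}.
\]
Therefore $\meas U\gg16^{-k}T$. The translate $U+u$ lies in $[T,2T]$, and $1\le k\ll V^2/\log(Y^3)$, so the theorem follows.\qed

\section{Proof of Theorem \ref{thm2}}
This time define $Y$ by $\log T=Y^3V^2\log V$, so that $Y\ge\widetilde\kappa^{-2/3}$. Define $\lambda$ and $k$ in terms of $Y$ as before, and take $\eps\coloneqq1/Y$. The inequalities between the parameters in Section~\ref{sec:thm1} remain true, and again $\eps\lambda^{-1}\log T=YV^2$. The only step that needs a new justification is $\eps M\le B/2$. We shall show that
\begin{equation}\label{eq:twisted}
\av{w(t)|\zeta(\tfrac12+i(t+u))|^2}\ll e^{8B}\log T\qquad(|u|\le H).
\end{equation}
Given this, the first inequality in \eqref{eq:M} and Cauchy's inequality yield $M\ll B+\log\log T\le B+\lambda$. Then $\eps M\ll B/Y+\log V$, so $\eps M\le B/2$ as required.

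The approximate functional equation \cite[Thm.~4.13]{titchmarsh} gives
\[
|\zeta(\tfrac12+i\tau)|\le2\,\bigg|\sum_{n\le\sqrt{\tau/2\pi}}n^{-1/2-i\tau}\bigg|+O(1)\qquad(T\le\tau\le2T).
\]
Take $\tau=t+u$, and divide $I$ into intervals $J$ of length $\asymp T^{3/4}$. As $t$ runs through $J$, the sum gains $O(T^{1/4})$ terms, each of size $O(T^{-1/4})$. So on $J$ we may replace it by $G(t)=\sum_{n\le x}n^{-1/2-iu-it}$, where $x\le\sqrt T$ does not depend on $t$.

Write $R(t)=\sum_ar(a)a^{-it}$ for the resonator of Section~\ref{sec:primes}. The product $GR$ has length at most $T^{3/4}$. The mean value theorem $\int_J|\sum_{n\le N}c_nn^{-it}|^2\,dt\ll(|J|+N)\sum|c_n|^2$ of \cite{mv} therefore gives
\[
\frac1{|J|}\int_J|GR|^2\,dt\ll\sum_{a,b}|r(a)r(b)|\sum_{\substack{m,n\le x\\am=bn}}\frac1{\sqrt{mn}}\ll\log T\sum_{a,b}|r(a)r(b)|\frac{(a,b)}{\sqrt{ab}}.
\]
In the second step we wrote $m=hb/(a,b)$ and $n=ha/(a,b)$, and summed over $h\le x$.

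The last sum factors over the classes $\mathcal P_j$. In the $j$th factor, each of $a$ and $b$ is either $1$ or a prime $p\in\mathcal P_j$, and $|r(p)|=1/(s_j\sqrt p)$. The terms with $a=b$ contribute $2$, those with exactly one of $a,b$ equal to $1$ contribute $2s_j$, and the rest contribute at most $s_j^2$. By \eqref{eq:B}, the sum is at most
\[
\prod_{j=1}^k(2+2s_j+s_j^2)\le2^k\exp\Big(\sum_{j=1}^ks_j\Big)\le2^ke^{8B}.
\]
Averaging over the intervals $J$ and dividing by $\av{|R|^2}\asymp2^k$ proves \eqref{eq:twisted}, and with it the theorem.\qed

\end{document}
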